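\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[General elliptic boundary problems]{Eigenfunction and Riesz mean estimates for general elliptic boundary problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Our aim is to show that H\"ormander's $L^\infty$ bound for eigenfunctions holds up to the boundary for self-adjoint elliptic boundary problems of every order, for systems as well as for single equations. The same proof handles corners, mixed boundary conditions and jumps in the coefficients. From this we deduce the sharp $L^1$ theorem for Riesz means, including the weak type endpoint.

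Let $\Omega$ be an open subset of a closed connected Riemannian manifold of dimension $n\ge2$, with distance function $d$. Put $M=\overline\Omega$ and $B(x,r)=\{z\in\Omega:d(x,z)<r\}$. Functions will be sections of a Hermitian vector bundle defined near $M$. We consider two types of self-adjoint operators $P$ of order $m$.

\smallskip
\noindent{\bf Type I.} Here $M$ is a manifold with smooth boundary, and $P$ is an elliptic differential operator of order $m\ge1$ with smooth coefficients. It is self-adjoint on
$$\{u\in W^{m,2}(\Omega):\ B_ju|_{\partial M}=0,\ 0\le j<m\},$$
where $B_j$ is a smooth differential operator of order $j$ with values in a vector bundle, possibly of rank zero. As usual, the $B_j$ satisfy the Shapiro--Lopatinskii condition and are normal, meaning that the coefficient of $\partial_\nu^j$ in $B_j$ is surjective. We assume nothing about the multiplicity of the characteristics or the geometry of $\partial M$, and $P$ need not be semibounded. Clamped and free plates, the Lam\'e system with fixed or traction-free boundary, and Dirac operators with local elliptic conditions are examples.

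\smallskip
\noindent{\bf Type II.} Here $m=2k$, $\Gamma\subset M$ is closed, and $V$ is the closure in $W^{k,2}(\Omega)$ of the elements that vanish near $\Gamma$. We take for $P$ the operator in $L^2(\Omega,\rho\,dx)$, $\inf\rho>0$, defined by a Hermitian form on $V$,
$$q(u,v)=\sum_{i,j\le k}\int_\Omega\langle a_{ij}\nabla^iu,\nabla^jv\rangle\,dx,\qquad q(u,u)\ge c\|u\|_{W^{k,2}}^2-C\|u\|_2^2 .$$
The data are required to be locally polyhedral, in the following sense. A finite family of hyperplanes cuts $\R^n$ into relatively open convex cells of various dimensions. We assume that $M$ is covered by finitely many smooth coordinate patches, each carrying such a family, in which $\Omega$ and $\Gamma$ are unions of cells. On each $n$-dimensional cell in $\Omega$, the density $\rho$ and the $a_{ij}$ are to be restrictions of $C^2$ functions. This covers manifolds with corners, arbitrary polyhedra, cracks, Zaremba's problem, and transmission across smooth or polyhedral interfaces. Such an $\Omega$ satisfies the cone condition. Hence the usual embedding and interpolation theorems hold, and $|B(x,r)|\approx r^n$ for $x\in\Omega$, $r\le1$.

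\smallskip
In both cases $P$ has discrete spectrum $\{\mu_j\}$. Write $\lambda_j=|\mu_j|^{1/m}$, let $e_j(f)$ be the projection of $f$ onto the $j$-th member of an orthonormal eigenbasis, and set
$$\chi_\lambda f=\sum_{|\lambda_j-\lambda|\le1}e_j(f).$$

For pointwise statements we need the following boundedness property at the scale of one wavelength. There are $a>0$ and an integer $J\ge1$ such that, for $x\in M$, $0<h\le1$ and $u$ in the domain of $P^J$,
\begin{equation}\label{S}
\|u\|_{L^\infty(B(x,h))}\le Ch^{-n/2}\sum_{l=0}^J\big\|e^{-a\,d(x,\cdot)/h}(h^mP)^lu\big\|_2 .
\end{equation}
This is a matter of elliptic regularity, and by itself it gives only $\|\chi_\lambda\|_{2\to\infty}=O(\lambda^{n/2})$. As we check at the end of Section 2, it holds for every operator of type I. For type II it holds when $m>n$, and in every dimension for scalar second order operators with real coefficients.

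Grieser \cite{G} obtained the bound $\lambda^{(n-1)/2}$ for Dirichlet and Neumann eigenfunctions of the Laplacian when the boundary is smooth. Sogge \cite{S1} proved it for the Dirichlet projections $\chi_\lambda$. Our first theorem shows that it is a general feature of elliptic problems.

\begin{theorem}\label{thm1}
Let $P$ be of type I or II. Then for $\lambda\ge1$,
\begin{equation}\label{ball}
\|\chi_\lambda f\|_{L^2(B(x,r))}\le Cr^{1/2}\|f\|_2,\qquad x\in M,\quad r\ge\lambda^{-1}.
\end{equation}
If \eqref{S} holds, and in particular for every $P$ of type I, then
\begin{equation}\label{sup}
\|\chi_\lambda f\|_\infty\le C\lambda^{(n-1)/2}\|f\|_2 .
\end{equation}
\end{theorem}

On closed manifolds \eqref{sup} comes from the work of Avakumovi\'c, Levitan and H\"ormander \cite{H}, and \eqref{ball} for the Laplacian is in \cite{S2}. With a boundary, the earlier results that we know concern the Laplacian. Xu \cite{X} treated Neumann clusters, and Christianson and Toth \cite{CT2} derived Grieser's bound from small ball estimates by a stationary argument. Sharp bounds for finite $p$ are studied in \cite{SS} and in the recent preprint \cite{Pre}. For corners there are the estimates of Blair, Ford and Marzuola \cite{BFM} on flat polygons and the small ball estimates of \cite{CT1} on convex planar domains. For higher order operators and systems, sharp asymptotics of the counting function are known from the work of Ivrii and Vassiliev; see \cite{I}, \cite{SV}. Grieser points out that \cite{I} also yields \eqref{sup} for the Laplacian. We have not found the uniform pointwise bound stated for general boundary problems, or for general corners and interfaces.

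By Weyl's law, \eqref{sup} cannot be improved for any $P$. Interpolation gives
\begin{equation}\label{Lp}
\|\chi_\lambda f\|_p\le C\lambda^{(n-1)(1/2-1/p)}\|f\|_2,\qquad 2\le p\le\infty .
\end{equation}
When $n=2$ this is optimal for every $p$, even among boundary problems for the flat Laplacian. Indeed, on $(\R/2\pi\mathbb Z)\times[0,1]$ the condition $\partial_2u=ib\,\partial_1u$, $0<b<1$, gives an operator of type I. Its eigenfunctions $e^{ilx_1-blx_2}$, $l=1,2,\dots$, have eigenvalues $(1-b^2)l^2$ and saturate \eqref{Lp}. Thus surface waves, like the Rayleigh waves of elasticity, can produce maximal growth with no focusing at all. We do not address the better exponents for finite $p$ that particular operators enjoy.

The proofs in \cite{G} and \cite{S1} combine a description of the reflected wave with the maximum principle. Neither tool is available here, and we construct no parametrix. We use only that, near a point $y$ about which the geometry is conical, $P$ is almost homogeneous under the dilations centered at $y$. This gives a positive commutator in the sense of Mourre \cite{Mo}, and it carries \eqref{ball} from the largest conical ball down to the scale $\lambda^{-1}$ in a single step. Every point can be reached in a bounded number of such steps. Dilations were used in a different way to study the wave kernel at a boundary by Melrose \cite{Me}, following Ivrii.

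Our second theorem concerns summability. If $P$ is bounded below, its Riesz means are
$$S^\delta_\lambda f=\sum_{\mu_j<\lambda^m}\Big(1-\frac{\mu_j}{\lambda^m}\Big)^\delta e_j(f).$$
Otherwise we use the weights $(1-\mu_j^2/\lambda^{2m})_+^\delta$.

\begin{theorem}\label{thm2}
Let $P$ be of type I, or of type II and satisfy \eqref{S}. If $1\le p\le\infty$ and $\delta>(n-1)|1/p-1/2|$, then uniformly in $\lambda\ge1$,
\begin{equation}\label{strong}
\|S_\lambda^\delta f\|_p\le C\|f\|_p .
\end{equation}
At the critical index $\delta=(n-1)/2$ we have, uniformly in $\lambda\ge1$ and $\alpha>0$,
\begin{equation}\label{weak}
|\{x\in\Omega:|S_\lambda^\delta f(x)|>\alpha\}|\le C\alpha^{-1}\|f\|_1 .
\end{equation}
\end{theorem}

For $p=1$ this is best possible, since \eqref{strong} fails at the critical index already on a flat torus. The case of the Dirichlet Laplacian in \eqref{strong} is due to Sogge \cite{S1}. On closed manifolds \eqref{weak} is due to Christ and Sogge \cite{CS}. Our passage from Theorem \ref{thm1} to Theorem \ref{thm2} follows \cite{S1} and, at the endpoint, Tao \cite{T}; see \cite{COSY} and \cite{SYY} for abstract versions of such arguments. In place of the wave group we use powers of the Cayley transform of $\lambda^{-m}P$.

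Throughout, $C$ and $c$ are positive constants that depend on the operator and the geometry, but not on $\lambda$, $x$ or $r$.

\section{Small ball and $L^\infty$ estimates for spectral clusters}

Here we prove Theorem \ref{thm1}. Put $\sigma=\rho^{1/2}$, with $\sigma=1$ for type I. After conjugating by $\sigma$, we may regard $P$ as self-adjoint in $L^2=L^2(\Omega,dx)$. This affects none of the statements above. Let $h=\lambda^{-1}$ and
$$T=h^mP,\qquad G=(T-i)^{-1},\qquad H=\frac{T^2-1}{T^2+1}=1+i(G-G^*).$$
Fix $u=\chi_\lambda f$, so that $\|Hu\|_2\le Ch\|u\|_2$, and define
$$\cN(y,r)=\sup_{t\ge r}\,t^{-1}\|u\|^2_{L^2(B(y,t))}.$$
The point $y$ need not lie in $M$. The estimate \eqref{ball} will follow from
\begin{equation}\label{goal}
\cN(x,h)\le C\|u\|_2^2 .
\end{equation}

For type I we use patches in which $\partial M$ is a hyperplane. In both cases we refine and shrink the patches so that the bundles are trivial over them and all the data have bounded derivatives. Call a Euclidean ball $D(y,R)$ in a patch \emph{conical} if every hyperplane of the patch that meets it passes through $y$. The proof rests on the next two results, of which the second is used to prove the first.

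\begin{proposition}\label{local}
There is $R_0>0$ such that, if $D(y,R)$ is conical and $R\le R_0$, then
$$\cN(y,h)\le C\,\cN(y,R+h).$$
\end{proposition}

\begin{proposition}\label{mourre}
Let $U_\theta=e^{i\theta A}$ be a strongly continuous unitary group on a Hilbert space, and let $H$ be self-adjoint with $\|H\|\le1$. Suppose that $\theta\mapsto U_{-\theta}HU_\theta$ is $C^2$ in norm, and that its derivatives $H'$, $H''$ at $0$ have norms at most $C_0$. Let $\mathcal H_0$ be a closed subspace, invariant under $U_\theta$ for $\theta\ge0$, on which
\begin{equation}\label{pos}
\langle H'w,w\rangle\ge\tfrac12\|w\|^2-C_0\|Hw\|^2 .
\end{equation}
Then there is $K_0\ge1$, depending only on $C_0$, such that
\begin{equation}\label{abs}
K\|(K-iA)^{-1}v\|^2\le32\,\|v\|\,\|Hv\|,\qquad v\in\mathcal H_0,\quad K\ge K_0 .
\end{equation}
\end{proposition}

Let us first deduce the theorem. If some hyperplanes have a common point, the distance from $y$ to their intersection is at most a constant times the largest of the distances from $y$ to them. If they have no common point, that largest distance is bounded below. Only finitely many subfamilies occur, so the constants are uniform.

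Fix a small $R_1\le R_0$. Let $R(y)$ be the minimum of $R_1$ and the distances from $y$ to the hyperplanes that do not contain it. Then $D(y,R(y))$ is conical. If $R(y)<R_1$, the preceding remarks give a point $y'$ with $|y-y'|\le CR(y)$ that lies on all the hyperplanes through $y$ and on at least one more. Since $B(y,t)\subset B(y',Ct)$ for $t\ge R(y)$, Proposition \ref{local} yields
$$\cN(y,h)\le C\,\cN(y,R(y)+h)\le C\,\cN(y',h).$$
Start at $y=x$, in a patch whose edge is at a distance bounded below from $x$, and repeat. The number of steps is at most the number of hyperplanes, so all the balls stay in the patch if $R_1$ is small. We end at a point $y$ with $R(y)=R_1$, where $\cN(y,h)\le C\cN(y,R_1)\le C\|u\|_2^2$. This proves \eqref{goal}.

Each $T^lu$, $l\le J$, lies in the range of $\chi_\lambda$ and has norm at most $C\|f\|_2$. Summing \eqref{ball} over dyadic radii gives $\|e^{-a\,d(x,\cdot)/h}T^lu\|_2\le Ch^{1/2}\|f\|_2$. Hence \eqref{S} implies \eqref{sup}.

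\medskip
\noindent{\bf Proof of Proposition \ref{mourre}:} This is a localized form of the Besov space version of Mourre's estimate, due to Jensen and Perry \cite{JP}. We give a direct commutator proof, in the spirit of \cite{GJ} and \cite{Ge}.

For $s>0$ put
$$Q_s=(s-iA)^{-1}=\int_0^\infty e^{-s\theta}U_\theta\,d\theta .$$
This operator is normal, has norm at most $1/s$, and preserves $\mathcal H_0$. Differentiation in $\theta$ shows that $H$ and $H'$ preserve the domain of $A$, with $H'=i[H,A]$ and $H''=i[H',A]$. Consequently
\begin{equation}\label{comm}
[H,Q_s]=Q_sH'Q_s=H'Q_s^2-Q_sH''Q_s^2 .
\end{equation}
Let $\mu=\sup_{s\ge K_0}s\|Q_sv\|^2$, which is finite. Fix $K\ge K_0$ and set $w=Q_Kv\in\mathcal H_0$.

We apply \eqref{comm} to $v$, pair with $v$, take real parts and integrate over $s\ge K$. On the left,
$$\re\langle[H,Q_s]v,v\rangle=\re\langle(Q_s-Q_s^*)v,Hv\rangle .$$
The integral of $Q_s-Q_s^*=2iA(s^2+A^2)^{-1}$ over any compact interval in $(0,\infty)$ has norm at most $\pi$. On the right, $\int_K^\infty Q_s^2\,ds=Q_K$, while
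$$|\langle H''Q_s^2v,Q_s^*v\rangle|\le C_0s^{-1}\|Q_sv\|^2\le C_0\mu s^{-2}.$$
Therefore
\begin{equation}\label{upper}
\re\langle H'w,v\rangle\le\pi\|v\|\,\|Hv\|+C_0\mu/K .
\end{equation}

On the other hand $v=(K-iA)w$, so
$$\re\langle H'w,v\rangle=K\langle H'w,w\rangle-\tfrac12\langle H''w,w\rangle .$$
By \eqref{comm}, $Hw=Q_K(Hv+H'w)$, whence $\|Hw\|\le K^{-1}(\|Hv\|+C_0\|w\|)$. If $K_0$ is large, \eqref{pos} now gives
$$\re\langle H'w,v\rangle\ge\tfrac14K\|w\|^2-\tfrac12\|Hv\|^2 .$$
Combine this with \eqref{upper} and $\|Hv\|\le\|v\|$, and take the supremum over $K\ge K_0$. If also $K_0\ge8C_0$, we get $\mu/4\le4\|v\|\,\|Hv\|+\mu/8$, which is \eqref{abs}. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{local}:} For $K\ge1$ we have $\cN(y,r)\le K\cN(y,Kr)$. We may therefore assume that $h/R$ is smaller than any prescribed constant.

\smallskip
\emph{Step 1: the resolvent.} Dilations do not preserve the domain of $P$, so we first express $G$ through an operator between spaces that they do preserve. We give $W^{s,2}$ the norm $\sum_{l\le s}\|(h\nabla)^lg\|_2$.

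For type I, extend the $B_j$ to a collar. Let $X=W^{m,2}$ and $Y=L^2\oplus\bigoplus_jY_j$, where $Y_j$ is the space of boundary values of $W^{m-j,2}$ with the quotient norm. Put
$$Lg=\big((h^mP-i)g,\,(h^jB_jg|_{\partial M})_j\big),\qquad L^\circ g=(h^mPg,0),\qquad \iota f=(f,0).$$
For type II, let $X=V$, let $Y$ be its antidual, and let $\iota:L^2\to Y$ be the inclusion. Put
$$L^\circ g=h^mq(g,\cdot),\qquad Lg=L^\circ g-i\,\iota(\rho g).$$

In both cases $L:X\to Y$ and its inverse are bounded uniformly for $0<h\le1$. For type II this is the Lax--Milgram lemma: the imaginary part of $(Lg)(g)$ controls $\|g\|_2^2$, and then the real part controls $\|g\|_X^2$. For type I the elliptic estimate gives $\|Gf\|_X\le C\|f\|_2$, so it remains to lift boundary data. The trace theorem, rescaled by $h$, provides for each $\gamma\in Y_j$ a function $g$ with $\|g\|_X\le C\|\gamma\|_{Y_j}$, whose normal derivatives of order less than $j$ vanish on $\partial M$, and for which $h^jB_jg|_{\partial M}=\gamma$. Here normality is used to solve for $(h\partial_\nu)^jg$. Such a $g$ is annihilated on $\partial M$ by $B_0,\dots,B_{j-1}$, so the boundary conditions can be met one after another.

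Thus $G=\sigma\cG$, where $\cG=L^{-1}\iota\sigma:L^2\to X$ is uniformly bounded. Write $|g|_h=\sum_l|(h\nabla)^lg|$, summing over the orders that occur in the norm of $X$. We claim that for some $a>0$, all $y$ and all $r\ge h$,
\begin{equation}\label{CT}
\big\|e^{\pm a\,d(y,\cdot)/r}|\cG f|_h\big\|_2\le C\big\|e^{\pm a\,d(y,\cdot)/r}f\big\|_2 .
\end{equation}
This is the argument of Combes and Thomas \cite{CoT}. Let $\phi$ be $\pm a\,d(y,\cdot)/r$ mollified at scale $h$. Then $(h\nabla)^l\phi=O(a)$ for $l\ge1$, so $e^\phi Le^{-\phi}=L+O(a)$ as a map $X\to Y$. For small $a$ this has a uniformly bounded inverse, and \eqref{CT} follows.

Next let $\zeta(x)=\zeta_0((x-y)/R)$, with a fixed real $\zeta_0\in C_0^\infty(D(0,1))$. We have $[\zeta,\cG]=L^{-1}[L,\zeta]\cG$. By Leibniz' rule, $\|[L,\zeta]g\|_Y$ is at most $Ch/R$ times the $L^2$ norm of $|g|_h$ over $D(y,R)$. Hence \eqref{CT} gives
\begin{equation}\label{cut}
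\|[\zeta,\cG]f\|_X\le C\frac hR\,\big\|e^{-a\,d(y,\cdot)/R}f\big\|_2 .
\end{equation}
Everything in this step also applies to $G^*$, with $-i$ in place of $i$.

\smallskip
\emph{Step 2: the commutator.} Choose a frame in the patch in which the $L^2$ norm is the standard one for Lebesgue measure. Fix a real $\beta\in C_0^\infty(D(0,1))$ equal to $1$ on $D(0,3/4)$, and let $\Phi_\theta$ be the flow of
$$Z(x)=\beta\big((x-y)/R\big)(x-y).$$
It moves the points of $D(y,R)$ along rays from $y$ and fixes all other points. Since the ball is conical, it preserves every cell. Hence
$$U_\theta g=(\det D\Phi_\theta)^{1/2}\,g\circ\Phi_\theta$$
is a unitary group $e^{i\theta A}$ on $L^2$ that preserves $X$. A function that lies in $W^{1,2}$ on each open cell belongs to the domain of $A$, and $iAg=Z\cdot\nabla g+\frac12(\operatorname{div}Z)g$.

Let $U_\theta$ act on $Y$ by duality for type II. For type I let it act on each component by the formula above, with an extra factor $e^{j\theta}$ on $Y_j$. With $L_\theta=U_{-\theta}LU_\theta$ and $\sigma_\theta=\sigma\circ\Phi_{-\theta}$ we have
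\begin{equation}\label{conj}
U_{-\theta}GU_\theta=\sigma_\theta L_\theta^{-1}\iota\,\sigma_\theta .
\end{equation}
Write $L_\theta$ in terms of the derivatives $h\partial$. Its coefficients are built from those of $L$, composed with $\Phi_{-\theta}$, and from $D\Phi_\theta$ and its $h\partial$-derivatives. Now $\Phi_\theta$ is a fixed flow rescaled by $R\ge h$, and it keeps each point in its own cell. Therefore $L_\theta:X\to Y$ and $\sigma_\theta\in L^\infty$ are $C^2$ in $\theta$, with uniformly bounded derivatives for $|\theta|\le1$. By \eqref{conj}, $U_{-\theta}HU_\theta$ is $C^2$ in norm and $\|H'\|+\|H''\|\le C$.

On $D(y,R/2)$, for small $\theta$, the flow is the dilation by $e^\theta$. A coefficient $h^{m-l}b(x)$ of a term of $L^\circ$ with $l$ derivatives in all thus becomes
$$e^{l\theta}h^{m-l}\,b\big(y+e^{-\theta}(x-y)\big).$$
Its derivative at $\theta=0$ is $m$ times the original coefficient, up to an error $O(R)$. A coefficient $h^{j-l}b(x)$ of $h^jB_j$ becomes $e^{(l-j)\theta}h^{j-l}b(y+e^{-\theta}(x-y))$. Its derivative at $0$ is $O(R)$, together with all its $h\partial$-derivatives. The $\theta$-derivatives of $\sigma_\theta$ and $\sigma_\theta^2$ are $O(R)$ as well. Thus the derivative of $L_\theta$ at $0$ is
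$$L'=mL^\circ+\cE,\qquad \|\cE\|_{X\to Y}\le C,\qquad \|\cE\zeta\|_{X\to Y}\le CR,$$
where $\zeta$ is a cutoff as in Step 1 that is supported in $D(y,R/2)$ and equals $1$ on $D(y,R/4)$.

Let $\mathcal H_0$ consist of the functions in $L^2$ that vanish outside $D(y,R/4)$. It is invariant under $U_\theta$ for $\theta\ge0$. If $w\in\mathcal H_0$, then $\cG w=\zeta\cG w-[\zeta,\cG]w$, so \eqref{cut} gives $\|\cE\cG w\|_Y\le C(R+h/R)\|w\|_2$. Since $L^\circ\cG=\iota\sigma TG$, the derivative $G'$ of \eqref{conj} at $0$ satisfies
$$\|G'w+mTG^2w\|_2\le C(R+h/R)\|w\|_2 .$$
We have $H'=-2\im G'$ and $2\im(TG^2)=4T^2(1+T^2)^{-2}=1-H^2$. Therefore
$$\langle H'w,w\rangle\ge\big(m-C(R+h/R)\big)\|w\|_2^2-m\|Hw\|_2^2 .$$
This is \eqref{pos} when $R_0$ and $h/R$ are small.

\smallskip
\emph{Step 3: return to balls.} Let $v\in\mathcal H_0$ and $r\ge h$. Since $|Z|\le Cd(y,\cdot)$ and $\sigma$ is $C^1$ on each cell,
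$$|AGf|\le C\Big(1+\frac{d(y,\cdot)}h\Big)|\cG f|_h\le C\frac rh\,e^{a\,d(y,\cdot)/r}|\cG f|_h .$$
By \eqref{CT}, the operators $AG1_{B(y,r)}$ and $AG^*1_{B(y,r)}$ have norm at most $Cr/h$. Take $K=K_0r/h$ and write $v=(K-iA)w$. Passing to adjoints, we find that $Gv$ and $G^*v$ have norm at most $CK\|w\|_2$ in $L^2(B(y,r))$. As $v=Hv-i(G-G^*)v$, Proposition \ref{mourre} gives
\begin{equation}\label{key}
\|v\|^2_{L^2(B(y,r))}\le C\,\frac rh\,\|v\|_2\,\|Hv\|_2 .
\end{equation}

We apply this to $v=\zeta_1u$, where $\zeta_1$ is a cutoff supported in $D(y,R/4)$ and equal to $1$ on $D(y,R/8)$. Write $\cN=\cN(y,R)$. Then
$$\|v\|_2^2+\|e^{-a\,d(y,\cdot)/R}u\|_2^2\le CR\,\cN,\qquad \|u\|_2^2\le C\cN .$$
By \eqref{cut},
$$\|Hv\|_2\le C\|Hu\|_2+\|[H,\zeta_1]u\|_2\le ChR^{-1/2}\cN^{1/2}.$$
So \eqref{key} shows that $r^{-1}\|u\|_{L^2(B(y,r))}^2\le C\cN$ for $h\le r\le cR$. For $r\ge cR$ this is obvious. Since $\cN\le2\cN(y,R+h)$, the proof is finished. \qed

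\medskip
It remains to verify \eqref{S} in the cases listed in the introduction. For type I, the functions $T^lu$, $l<J$, satisfy the boundary conditions. We rescale $B(x,2h)$ to unit size and apply the local estimates of \cite{ADN} $J$ times. When $mJ>n/2$, Sobolev's inequality gives \eqref{S}, even with the norms on the right taken over $B(x,2h)$. For type II with $m>n$, we apply \eqref{CT} with $r=h$ to $f=(T-i)u$ and use $\|g\|_\infty\le Ch^{-n/2}\|g\|_X$.

Finally, consider a real scalar operator of order two. The space $V$ satisfies Sobolev's inequality and is stable under truncations and smooth multipliers. The heat kernel therefore has the standard Gaussian upper bound $Ct^{-n/2}e^{Ct-c\,d(x,y)^2/t}$; see \cite[Chapter 6]{O}. For a large constant $b$ and $J>n/2$, integration in $t$ bounds the kernel of $(b+h^2P)^{-J}$ by $Ch^{-n}e^{-c\,d(x,y)/h}$. This implies \eqref{S}.

\section{Strong and weak type estimates for Riesz means}

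We keep the notation $h$, $T$ and $G$. Theorem \ref{thm2} is contained in the following statement.

\begin{proposition}\label{riesz}
Let $P$ be as in Theorem \ref{thm2} and let $\varphi\in C_0^\infty(\R)$. Then \eqref{strong} and \eqref{weak} hold with $S_\lambda^\delta$ replaced by $S=\varphi(T)(1-T)_+^\delta$.
\end{proposition}

Indeed, if $P$ is bounded below, then $S^\delta_\lambda$ has this form with $\varphi$ independent of $\lambda\ge1$. Otherwise $P$ is of type I, and $S_\lambda^\delta$ is the sum of one such operator for $P$ and one for $-P$.

Let $\Theta=2\operatorname{arccot}T-\pi/2$, where $\operatorname{arccot}$ takes values in $(0,\pi)$. Then
$$e^{i\Theta}=2G-i,\qquad e^{-i\Theta}=2G^*+i,$$
and $\Theta\equiv0$ modulo $2\pi$ exactly when $T=1$. For a $2\pi$-periodic function $\psi$ we write
$$[\psi]=G^J\psi(\Theta)G^{*J}=\psi(\Theta)(1+T^2)^{-J}.$$
Bounds for periodic functions of $\vartheta$ will refer to $|\vartheta|\le\pi$. We need two facts about these operators.

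\begin{lemma}\label{kernel}
Let $t\ge1$. If $|\psi(\vartheta)|\le(1+t|\vartheta|)^{-1}$, then
\begin{equation}\label{L2}
\|\psi(\Theta)G^{*J}\|_{1\to2}^2\le Ch^{-n}(t^{-1}+h).
\end{equation}
If $\psi$ is a trigonometric polynomial of degree at most $t$ and $|\psi|\le1$, then the kernel of $[\psi]$ satisfies
\begin{equation}\label{tail}
|[\psi](x,y)|\le Ch^{-n}e^{-c\,d(x,y)/h}\quad\text{when } d(x,y)\ge C_1th .
\end{equation}
\end{lemma}

\noindent{\bf Proof of Lemma \ref{kernel}:} For $l\le J$, the operator $T^lG^J$ is a polynomial in $G$. Let $\phi=\pm a\,d(z,\cdot)/h$, with $z\in M$ and $a$ small. Then \eqref{S} and \eqref{CT} give
\begin{equation}\label{smooth}
\|e^\phi G^Je^{-\phi}\|_{2\to\infty}\le Ch^{-n/2},\qquad\|e^\phi e^{il\Theta}e^{-\phi}\|_{2\to2}\le C^{|l|},\quad l\in\mathbb Z.
\end{equation}
We use the first bound, its adjoint and the second bound, choosing $z$ within distance $h$ of $y$. This gives $|[\psi](x,y)|\le Ch^{-n}e^{Ct-a\,d(x,y)/h}$, and \eqref{tail} follows.

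To prove \eqref{L2}, note that $|\psi(\Theta)|\le C/t$ on the part of the spectrum where $|T-1|\ge1/2$. Since $\|G^{*J}\|_{1\to2}\le Ch^{-n/2}$ by \eqref{S}, this part contributes $O(h^{-n}t^{-2})$. On the rest, $|\Theta|\approx h|\lambda_j-\lambda|$. We split it into unit intervals in $\lambda_j$ and use orthogonality and the dual of \eqref{sup}. Its contribution is at most
$$Ch^{1-n}\sum_{l\ge0}(1+thl)^{-2}\le Ch^{-n}(h+t^{-1}).$$
This proves the lemma. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{riesz}:} We have $S=[F]$, where $F$ is periodic, independent of $\lambda$, and smooth away from $0$. Near $0$ it is $\vartheta_+^\delta$ times a smooth function. Its Fourier coefficients $\hat F(l)$ therefore form a symbol of order $-1-\delta$. Choose $\beta\in C_0^\infty(-1,1)$ equal to $1$ near $0$, and for $k\ge0$ let $F_k$ have Fourier coefficients $\beta(2^{-k}l)\hat F(l)$. Summation by parts gives
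\begin{equation}\label{approx}
|F(\vartheta)-F_k(\vartheta)|\le C2^{-k\delta}(1+2^k|\vartheta|)^{-3}.
\end{equation}

Put $F_{-1}=0$ and apply Lemma \ref{kernel} to $2^{k\delta}(F_k-F_{k-1})$ with $t=2^k$. We use \eqref{L2} and the Cauchy--Schwarz inequality where $d(x,y)\le C_12^kh$, and \eqref{tail} elsewhere. The result is
$$2^{k\delta}\|[F_k-F_{k-1}]\|_{1\to1}\le C+C\min(2^kh,1)^{n/2}h^{-n/2}(2^{-k}+h)^{1/2}\le C2^{k(n-1)/2}.$$
By duality the same bound holds on $L^\infty$. On $L^2$ the norm of $[F_k-F_{k-1}]$ is $O(2^{-k\delta})$. Interpolating and summing over $k$, we obtain \eqref{strong}.

Now let $\delta=(n-1)/2$. The function
$$\omega_k(\vartheta)=2^{-3k}\sum_{l=1}^{2^k}\frac{\sin^2(l\vartheta/2)}{\sin^2(\vartheta/2)}\approx(1+2^k|\vartheta|)^{-2}$$
is a trigonometric polynomial of degree less than $2^k$. Choose $c_k=O(2^{-k\delta})$ so that $\tilde F_k=F_k+c_k\omega_k^2$ agrees with $F$ at $0$. Since $\delta>1/4$ and $|e^{il\vartheta}-1|\le2|l\vartheta|^{1/4}$, the decay of $\hat F$ and Bernstein's inequality for $\omega_k^2$ give $|F-\tilde F_k|\le C2^{-k\delta}(2^k|\vartheta|)^{1/4}$. Together with \eqref{approx} this shows that
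$$F-\tilde F_k=2^{-k\delta}\eta_k\omega_k,\qquad|\eta_k(\vartheta)|\le C\min\big\{(2^k|\vartheta|)^{1/4},(2^k|\vartheta|)^{-1}\big\}.$$
In particular $\sum_k|\eta_k|^2\le C$.

As $\Omega$ has finite measure, we may assume that $\alpha/\|f\|_1$ is large. Make a Calder\'on--Zygmund decomposition $f=g+\sum b_\nu$ at height $\alpha$. The $b_\nu$ are supported in balls $B_\nu$ with bounded overlap, and
$$\|g\|_2^2\le C\alpha\|f\|_1,\qquad\|b_\nu\|_1\le C\alpha|B_\nu|,\qquad\sum|B_\nu|\le C\alpha^{-1}\|f\|_1 .$$
Let $b^0$ be the sum of the $b_\nu$ whose balls have radius at most $h$. For $k\ge1$ let $b^k$ be the sum of those with radius in $(2^{k-1}h,2^kh]$. Only $k$ with $2^kh\le C$ occur, and
\begin{equation}\label{dens}
\int_{B(x,r)}|b^k|\le C\alpha r^n,\qquad r\ge2^kh .
\end{equation}
We write
\begin{equation}\label{split}
Sf=Sg+\sum_k[\tilde F_k]b^k+\sum_k2^{-k\delta}\eta_k(\Theta)[\omega_k]b^k .
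\end{equation}

The first term has squared $L^2$ norm at most $C\alpha\|f\|_1$. In the second, $[\tilde F_0]$ is uniformly bounded on $L^1$ by Lemma \ref{kernel}. By \eqref{tail}, the terms with $k\ge1$ have total $L^1$ norm at most $C\|f\|_1$ outside the union of fixed dilates of the $B_\nu$. That union has measure at most $C\alpha^{-1}\|f\|_1$.

For the third term, \eqref{L2} shows that the kernel of
$$[\omega_k^2]=\big(\omega_k(\Theta)G^{*J}\big)^*\big(\omega_k(\Theta)G^{*J}\big)$$
is $O(h^{-n}2^{-k})$. With \eqref{tail} and \eqref{dens} this gives $\|[\omega_k^2]b^k\|_\infty\le C\alpha2^{k(n-1)}$. Hence
$$\|[\omega_k]b^k\|_2^2\le\langle[\omega_k^2]b^k,b^k\rangle\le C\alpha\,2^{2k\delta}\|b^k\|_1 .$$
Since $\sum|\eta_k|^2\le C$, the spectral theorem and the Cauchy--Schwarz inequality bound the squared $L^2$ norm of the third term by
$$C\sum_k2^{-2k\delta}\|[\omega_k]b^k\|_2^2\le C\alpha\|f\|_1 .$$
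Chebyshev's inequality, applied to each of the three terms in \eqref{split}, now proves \eqref{weak}. \qed

\begin{thebibliography}{COSY}

\bibitem[ADN]{ADN} S. Agmon, A. Douglis and L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. 17 (1964).

\bibitem[BFM]{BFM} M. Blair, G. A. Ford and J. Marzuola, \emph{$L^p$-bounds on spectral clusters associated to polygonal domains}, Rev. Mat. Iberoam. 34 (2018).

\bibitem[COSY]{COSY} P. Chen, E. M. Ouhabaz, A. Sikora and L. Yan, \emph{Restriction estimates, sharp spectral multipliers and endpoint estimates for Bochner--Riesz means}, J. Anal. Math. 129 (2016).

\bibitem[CS]{CS} M. Christ and C. D. Sogge, \emph{The weak type $L^1$ convergence of eigenfunction expansions for pseudodifferential operators}, Invent. Math. 94 (1988).

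\bibitem[CT1]{CT1} H. Christianson and J. Toth, \emph{Small-scale mass estimates for Neumann eigenfunctions: piecewise smooth planar domains}, arXiv:2309.10875.

\bibitem[CT2]{CT2} H. Christianson and J. Toth, \emph{Non-concentration estimates for Laplace eigenfunctions on compact $C^\infty$ manifolds with boundary}, arXiv:2412.17935.

\bibitem[CoT]{CoT} J. M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973).

\bibitem[Ge]{Ge} C. G\'erard, \emph{A proof of the abstract limiting absorption principle by energy estimates}, J. Funct. Anal. 254 (2008).

\bibitem[GJ]{GJ} S. Gol\'enia and T. Jecko, \emph{A new look at Mourre's commutator theory}, arXiv:math/0607275.

\bibitem[G]{G} D. Grieser, \emph{Uniform bounds for eigenfunctions of the Laplacian on manifolds with boundary}, Comm. Partial Differential Equations 27 (2002).

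\bibitem[H]{H} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968).

\bibitem[I]{I} V. Ivrii, \emph{Microlocal Analysis and Precise Spectral Asymptotics}, Springer, 1998.

\bibitem[JP]{JP} A. Jensen and P. Perry, \emph{Commutator methods and Besov space estimates for Schr\"odinger operators}, J. Operator Theory 14 (1985).

\bibitem[Me]{Me} R. Melrose, \emph{The trace of the wave group}, Contemp. Math. 27 (1984).

\bibitem[Mo]{Mo} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981).

\bibitem[O]{O} E. M. Ouhabaz, \emph{Analysis of Heat Equations on Domains}, Princeton University Press, 2005.

\bibitem[Pre]{Pre} \emph{Sharp $L^p$ bounds for spectral clusters on compact manifolds with boundary}, preprint, arXiv:2612.43610.

\bibitem[SV]{SV} Yu. Safarov and D. Vassiliev, \emph{The Asymptotic Distribution of Eigenvalues of Partial Differential Operators}, Amer. Math. Soc., 1997.

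\bibitem[SYY]{SYY} A. Sikora, L. Yan and X. Yao, \emph{Sharp spectral multipliers for operators satisfying generalized Gaussian estimates}, J. Funct. Anal. 266 (2014).

\bibitem[SS]{SS} H. F. Smith and C. D. Sogge, \emph{On the $L^p$ norm of spectral clusters for compact manifolds with boundary}, Acta Math. 198 (2007).

\bibitem[S1]{S1} C. D. Sogge, \emph{Eigenfunction and Bochner Riesz estimates on manifolds with boundary}, Math. Res. Lett. 9 (2002).

\bibitem[S2]{S2} C. D. Sogge, \emph{Localized $L^p$-estimates of eigenfunctions: a note on an article of Hezari and Rivi\`ere}, Adv. Math. 289 (2016).

\bibitem[T]{T} T. Tao, \emph{Weak-type endpoint bounds for Riesz means}, Proc. Amer. Math. Soc. 124 (1996).

\bibitem[X]{X} X. Xu, \emph{Eigenfunction estimates for Neumann Laplacian and applications to multiplier problems}, Proc. Amer. Math. Soc. 139 (2011).

\end{thebibliography}

\end{document}
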